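# Constant-Factor Edit Distance in Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that approximates the edit distance of two length-$n$ strings within an absolute constant factor in time $O(n)$. A constant factor was previously known only in time $n^{1+o(1)}$, and linear time was known to give only polynomial factors.

The result follows from a sublinear-time algorithm. There is an absolute constant $C$ such that, for every $\varepsilon>0$ and all $k\ge n^\varepsilon$, the $(k,Ck)$-gap edit distance problem can be solved in time $n^{1-\Omega(1/\log\log n)}$. To our knowledge this is the first sublinear-time algorithm for a constant gap. For $k\ge\sqrt n$ it is also the first for any subpolynomial gap.

The algorithm turns one pair of long strings into all-pairs problems on many short strings, which it solves by rectangular matrix multiplication. Sampling alone costs more than the matrix multiplication saves, so the main work is to make this reduction cheaper.

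## 1 Introduction

The edit distance $\mathrm{ED}(X,Y)$ is the least number of insertions, deletions and substitutions that turn $X$ into $Y$. Computing it exactly takes essentially quadratic time under the Strong Exponential Time Hypothesis [BI15], and much work has gone into approximating it. In linear time, the Landau–Vishkin algorithm gives the factor $O(\sqrt n)$ [LV88, LMS98]. Much better factors are known in slightly more time: subpolynomial in time $n^{1+o(1)}$ [AO12], and polylogarithmic in time $n^{1+\varepsilon}$ [AKO10]. After the first constant factor in strongly subquadratic time [CDGKS20], Andoni and Nosatzki obtained a constant depending on $\varepsilon$ in time $n^{1+\varepsilon}$ [AN20]. Approximation schemes followed, in time $n^2/2^{\log^{\Omega(1)}n}$ [MR26] and then $n^{1+o(1)}$ [Ope26].

Whether a good approximation is possible in strictly linear time is a question about sublinear algorithms. In the *$(k,K)$-gap problem* one has random access to the strings and must distinguish distance at most $k$ from distance more than $K$. Distances up to $\sqrt n$ can be computed exactly in linear time. It therefore suffices to solve the gap problem in time $O(n/\log n)$ for every $k\ge\sqrt n$.

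The gap problem was introduced in [BEK+03] and studied further in [AO12, GKS19, KS20]. For all polynomial gaps it can be solved in time $\widetilde O(nk/K)$ [GKKS22], which yields an $n^\varepsilon$-approximation in linear time. Bringmann, Cassis, Fischer and Nakos reached the subpolynomial gap $(k,k^{1+o(1)})$ in time $O(n/k+k^{4+o(1)})$ [BCFN22]. This was improved to $O(n/k+k^{2+o(1)})$ in [BCFK24]. That paper poses two remaining challenges: constant gaps, and large $k$. Its bound stops being sublinear at $k=\sqrt n$, exactly where a linear-time approximation would need it.

**Our Contribution.** We obtain sublinear time for a constant gap and all polynomially large $k$.

**Theorem 1 (Main Theorem).** *There is an absolute constant $C$ with the following property. For every $\varepsilon>0$ there is $c>0$ such that, for all $k\ge n^\varepsilon$, the $(k,Ck)$-gap edit distance problem can be solved with high probability in time $O(n^{1-c/\log\log n})$.*

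**Corollary 2 (Linear Time).** *The edit distance of two strings of length at most $n$ can be approximated within an absolute constant factor in time $O(n)$, with high probability.*

The constant is large and we do not optimize it. The saving in Theorem 1 is subpolynomial. In particular, we do not reach the bounds $n^{o(1)}(n/k+\sqrt n)$ and $n^{o(1)}(n/k+\mathrm{poly}(k))$ asked for in [BCFK24].

**Our Techniques.** We combine four tools.

1. A sampling algorithm reduces long strings to short ones.
2. A low-rank filter compares many short strings at once. It combines a recursion in the style of Savitch [Sav70], the quadratic-form argument behind the Graham–Pollak theorem [GP71, Tve82], and grouping followed by matrix multiplication as in Valiant's correlation algorithm [Val15].
3. A dense-versus-sparse argument in the spirit of [CDGKS20] replaces the sampling once many pairs are compared together.
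4. A coarse version of the Landau–Vishkin waves, related to [GKS19, KS20], creates that many pairs in the first place.

**Comparison to the Almost-Linear Approximation Scheme [Ope26].** Our first tool follows the plan of [Ope26], which builds on [AKO10, MR26]. From there we take the ideas of predicting a narrow band from preliminary cost estimates, bounding wrong predictions by a telescoping variance, and running optimistic online prediction inside the band. We cannot use that result as a black box. We need an algorithm that works with an abstract table of tests, reads it non-adaptively, and has an explicit overhead. Appendix A proves such a version using multilevel Monte Carlo estimation [Gil08, SW23].

**Outline.** Section 2 fixes notation. Section 3 states the ingredients and explains how they fit together. Section 4 proves them and derives the main theorem, except for the sampling lemma, which is proved in Appendix A.

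## 2 Preliminaries

**Model.** We use a word RAM and a polynomially bounded integer alphabet. "With high probability" (w.h.p.) means with probability $1-n^{-a}$ for an arbitrarily large constant $a$. All guarantees below hold w.h.p., and all running times are expected until Section 4.5. We assume that $n$ is large. Powers of two may have negative exponents.

**Parameters.** Let $h=\log n$, $h_2=\log h$ and $h_3=\log h_2$. Let $B$ be the largest power of two not exceeding $h^{0.01}$, and let $B_*=B^{\lceil h_2\rceil}=2^{\Theta(h_2^2)}$. An integer is *admissible* if it is a power of $B_*$. Appending a common suffix preserves the edit distance, so we may assume that $n$ is admissible. For a sufficiently large absolute constant $c_H$, put
$$H(m)=m^{c_Hh_3/h_2}\cdot 2^{h^{0.995}},\qquad H=H(n).$$
Fix an admissible $g\in[H^{16},H^{17}]$, and put $z=n^{\varepsilon/10}$.

**Strings.** A *fragment* $x$ is a pointer into a string together with a length. Positions beyond a fragment refer to the surrounding string, which is padded indefinitely. For an interval $v=[i,j)$ and an integer shift $\sigma$, write $y_v=y[i..j)$ and $x_{v,\sigma}=x[i+\sigma..j+\sigma)$.

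**Alignments and Covers.** Let $|y|=|x|=\ell$. An optimal alignment assigns a shift $\sigma_i$ to each boundary $i$ of $y$, with $\sigma_0=\sigma_\ell=0$. The costs $c([i,j))=\mathrm{ED}(y[i..j),x[i+\sigma_i..j+\sigma_j))$ are additive and sum to $\mathrm{ED}(y,x)$. They satisfy $|\sigma_i-\sigma_j|\le c([i,j))$. We write $\sigma_v$ for the shift at the start of $v$.

A *cover* is a partition of $[0,\ell)$ into consecutive intervals $v_1,\dots,v_r$ with shifts $s_1,\dots,s_r$. Its *jump* is $\sum_{j=0}^r|s_{j+1}-s_j|$, where $s_0=s_{r+1}=0$. With the shifts $\sigma_{v_j}$ of an optimal alignment, the jump is at most $\mathrm{ED}(y,x)$.

**Proposition 3.**

* (a) $\mathrm{ED}(x_{v,\sigma},x_{v,\sigma'})\le2|\sigma-\sigma'|$, *and* $\mathrm{ED}(y_v,x_{v,\sigma})\le 2c(v)+2|\sigma-\sigma_v|$.
* (b) *For every cover,* $\mathrm{ED}(y,x)\le\sum_j\mathrm{ED}(y_{v_j},x_{v_j,s_j})+\mathrm{jump}$.
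* (c) *Deleting equally long prefixes from two strings does not increase their distance.*

*Proof.* Moving an endpoint of a fragment by one position is one edit, which gives (a). For (b), take $s\ge\max_j|s_j|$ and put $\Phi(i,\sigma)=\mathrm{ED}(x[-s..0)\,y[0..i),\,x[-s..i+\sigma))$. This function is 1-Lipschitz in $\sigma$, and across $v_j$ at shift $s_j$ it grows by at most $\mathrm{ED}(y_{v_j},x_{v_j,s_j})$. Moreover $\Phi(0,0)=0$ and $\Phi(\ell,0)=\mathrm{ED}(y,x)$. Part (c) is the monotonicity of the dynamic program along diagonals [Ukk85]. ∎

## 3 Overview

### 3.1 The Framework

**Definition 4 (Batch).** A *batch* $(\mathcal Y,\mathcal X,\ell,\theta)$ consists of two lists of fragments of admissible length $\ell\le n$ and a power of two $\theta$. Its *volume* is $V=|\mathcal Y||\mathcal X|\ell$. To *$\alpha$-solve* it is to accept every pair $(y,x)$ with $\mathrm{ED}(y,x)\le\theta$ and to reject every pair with $\mathrm{ED}(y,x)>\alpha\theta$.

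A batch with $\theta\ge\ell$ is *trivial* and takes time $O(V/\ell)$. The two lists play symmetric roles, so we may *swap* them. The input is a batch of volume $n$, and our aim is to solve it in much less time than its volume.

**First Ingredient: Sampling Covers.** Partition $[0,\ell)$ evenly by a complete $B$-ary tree with $m$ leaves, where $m$ is admissible. The nodes of admissible length are *probe nodes*. Let $\tau$ be a power of two and let $K=16\tau$. Let $\Gamma_\theta$ be the set of multiples of $\max(1,\theta)$ in $[-K,K]$, and let $\lfloor\sigma\rfloor_\theta$ denote rounding down to $\Gamma_\theta$.

A *test* is a triple $(v,\theta,\sigma)$ of a probe node, a power of two $\theta\in[\tau/m,K]$, and $\sigma\in\Gamma_\theta$. A fixed table says which tests pass. To *read* $(v,\theta)$ means to look up these tests for all $\sigma\in\Gamma_\theta$.

**Lemma 5 (Sampling Lemma).** *There is an algorithm with the following properties.*

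1. *It accepts if there are a cover $(v_j,s_j)$ by probe nodes and numbers $a_j\ge0$ with $\sum_j a_j+\mathrm{jump}\le\tau$, such that all tests $(v_j,\theta,\lfloor s_j\rfloor_\theta)$ with $\theta\ge a_j$ pass.*
2. *If it accepts, then there are a cover $(v_j,s_j)$ and passing tests $(v_j,\theta_j,s_j)$ with $\sum_j\theta_j+\mathrm{jump}=O(\tau)$.*
3. *Its reads do not depend on the table. For each $v$, the expected sum of $|\Gamma_\theta|$ over the reads $(v,\theta)$ is at most $H(m)$. It runs in time $mH(m)$.*

We run this algorithm with the same coins for all pairs of a batch. A read $(v,\theta')$ then asks for the *subbatch*
$$\mathrm{Sub}(v,\theta')=\big((y_v)_{y\in\mathcal Y},\ (x_{v,\sigma})_{x\in\mathcal X,\,\sigma\in\Gamma_{\theta'}},\ |v|,\ 4\theta'\big).$$

A *reduction to length $L$ with overhead $\omega$* generates such subbatches, with $|v|=L$ and $K\ge\theta$, of expected total volume $O(\omega V)$. It turns $\alpha$-solutions of them into an $O(\alpha)$-solution of the batch. The first list keeps its size. In every nontrivial subbatch,
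$$\text{the second list grows by a factor of at least }\max(1,\theta/L).\tag{1}$$

**Lemma 6 (Plain Reduction).** *For admissible $L\le\ell$, there is a reduction to length $L$ with overhead $H(\ell/L)$ that takes time $O(H(\ell/L)\,V/L)$.*

**Corollary 7 (Slow Estimates).** *For an absolute constant $c_0$, an estimate $\tilde d\in[\mathrm{ED},c_0\mathrm{ED}]$ for two fragments of the same length $\ell\le n$ can be computed in time $H^2\ell$.*

**Second Ingredient: Batches of Short Strings.** This lemma is the source of the saving.

**Lemma 8 (Short Strings).** *There is an admissible $\ell_1=n^{\Theta(1/h_2)}$, depending on $\varepsilon$, with the following property. For $1\le R\le O(h_3)$, a batch with $\ell=\ell_1^R$ and $|\mathcal Y|,|\mathcal X|\ge z$ can be $O(R)$-solved in time $\widetilde O(V/\ell)$. The constant in $O(R)$ is absolute.*

**Third Ingredient: Small Thresholds.** We use the following known fact.

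**Lemma 9 (Landau–Vishkin [LV88, FFM00]).** *After linear-time preprocessing of a collection of strings, one can decide in time $O(1+\theta^2)$ whether two of their fragments have distance at most $\theta$, and if so compute it.*

For collections much shorter than $n$, we first rename the characters by sorting, at the cost of a logarithmic factor.

### 3.2 A Coarse Algorithm

By (1), applying Lemma 6, swapping, and applying it again makes both lists long. The overhead is $H^2=n^{\Theta(h_3/h_2)}$, while Lemma 8 saves $n^{\Theta(R/h_2)}$. We therefore need $R=\Theta(h_3)$, and the approximation factor is not constant.

**Lemma 10 (Coarse Estimates).** *There is an integer $A=O(h_3)$ with the following property. Let $\ell\in[z^8,n]$ be admissible and let $u\ge z^8$. For two fragments of equal length at most $\ell$, an estimate in $[\mathrm{ED},A(\mathrm{ED}+u)]$ can be computed in time $\ell/g^{20}$.*

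### 3.3 Our Algorithm

To use Lemma 8 with $R=1$, we need total overhead $n^{o(1/h_2)}$. We get it from two further reductions.

**First Insight: Moderately Long Lists Make Sampling Cheap.** If a block of $y$ is close to many fragments of the other list, a random one of them can stand in for it. Otherwise the block has few close fragments, and finding them for a few blocks locates the alignment. This costs only a polylogarithmic factor each time the length shrinks by a factor of $H$.

**Lemma 11 (Long Lists).** *Let $|\mathcal Y|,|\mathcal X|\ge H^{15}$ and $\theta\ge1$, let $L\in[g,\ell)$ be admissible, and let $\alpha$ be constant. There is a reduction to length $L$ with overhead $2^{O(h_2^2)}$ that takes time $O(V/H)$.*

**Second Insight: Concentrated Edits Can Be Bridged.** We must still reach lists of size $H^{15}$. Sampling with few leaves is affordable, but a leaf holding a large share of the edits produces a subbatch whose lists hardly grow. Such leaves are few. At some scale their surroundings are so cheap that coarse estimates suffice there. We cross these regions by Landau–Vishkin waves.

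**Lemma 12 (Growing the Lists).** *Let $z^9\le\theta<\ell$ and $m=g^{8A}$. There is a reduction to length $\ell/m$ with overhead $H(m)$ that takes time $O(V/H)$. Every subbatch has threshold at least $\theta/m$, and its second list has size at least $H^{15}|\mathcal X|$.*

The overhead is small enough, because
$$\log H(m)=O(h\,h_3^3/h_2^2)=o(h/h_2).\tag{2}$$

**Putting the Pieces Together.** Each step below is applied to every nontrivial subbatch of the previous step.

> **Algorithm 1.**
> 1. Apply Lemma 12, swap, and apply Lemma 12 again.
> 2. Apply Lemma 11 with the largest admissible $L\le z^6$.
> 3. If the threshold is at most $z^2$, solve the batch by Lemma 9. Otherwise swap and apply Lemma 11 with $L=g$.
> 4. Apply Lemma 6 with $L=\ell_1$.
> 5. Solve the batch by Lemma 8 with $R=1$.

## 4 Our Algorithm in Detail

We repeatedly use the following consequence of Lemma 5(2) and Proposition 3(b). If every passing test $(v,\theta',\sigma)$ satisfies $\mathrm{ED}(y_v,x_{v,\sigma})=O(\alpha\theta')$, then acceptance implies $\mathrm{ED}(y,x)=O(\alpha\tau)$. Tests that we do not define fail.

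### 4.1 The Plain Reduction and Coarse Estimates

*Proof of Lemma 6.* Apply Lemma 5 with $m=\ell/L$ and $\tau=2\theta$. The test $(v,\theta',\sigma)$ at a leaf passes if $\mathrm{Sub}(v,\theta')$ accepts $(y_v,x_{v,\sigma})$. If $\mathrm{ED}(y,x)\le\theta$, take the cover by the leaves with shifts $\sigma_v$ and with $a_v=c(v)$. By Proposition 3(a), $\mathrm{ED}(y_v,x_{v,\lfloor\sigma_v\rfloor_{\theta'}})\le4\theta'$ for all $\theta'\ge c(v)$, so the pair is accepted. Volume and time follow from Lemma 5(3). ∎

*Proof of Corollary 7.* Test equality directly. Otherwise pad to an admissible length, apply Lemma 6 with $L=1$ for $\theta=1,2,4,\dots$, and return a constant times the least accepted threshold. ∎

*Proof of Lemma 10.* Pad the fragments to length $\ell$. Let $R=O(h_3)$ be minimal with $\ell_1^R\ge g^{21}$. It suffices to $O(R)$-solve the pair for each power of two $\theta\ge u$.

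Apply Lemma 6 with the largest admissible $L\le z^6$. A nontrivial subbatch compares one fragment with $N\ge z^2$ others.

If its threshold is at most $z^2$, these $N$ fragments lie within a string of length $O(L+Nz^2)$. Lemma 9 then solves it in time $\widetilde O(L+Nz^4)$, which is at most its volume divided by $z$.

Otherwise swap and apply Lemma 6 with length $\ell_1^R=n^{o(1)}$. By (1), both lists now have size at least $z$, and Lemma 8 applies. The total time is $\widetilde O(H^2\ell/\ell_1^R)\le\ell/g^{20}$. ∎

### 4.2 Batches of Short Strings

We prove Lemma 8. We use Coppersmith's theorem: an $N\times N^{0.17}$ matrix and an $N^{0.17}\times N$ matrix with $O(\log N)$-bit entries can be multiplied in time $\widetilde O(N^2)$ [Cop82, Wil14].

Let $\ell_1$ be the largest admissible number not exceeding $n^{c_1/h_2}$, for a small $c_1=c_1(\varepsilon)>0$. Put $\ell_j=\ell_1^j$ and $\eta=\ell^{-16}$.

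**Dictionaries.** We construct nonempty sets $Q_j$ of $\ell^{O(1)}$ words of length $\ell_j$, and we *mark* some pairs $(y,x)$. Let $\rho_j(u)$ be the distance from $u$ to $Q_j$. Let $C_0=1$ and $C_{j+1}=(1+1/R)C_j+165$, so that $C_R=O(R)$. The invariant is the following.

> $(I_j)$ If $(y,x)$ is unmarked, $u$ is a length-$\ell_j$ substring of $x$, and $w$ is any substring of $y$, then $\rho_j(u)\le C_j\,\mathrm{ED}(u,w)$.

We will mark $O(|\mathcal Y||\mathcal X|/\ell^2)$ pairs in expectation, and we compute their distances exactly. For an unmarked pair, let $q\in Q_R$ be nearest to $x$. By $(I_R)$, the sum $\mathrm{ED}(x,q)+\mathrm{ED}(q,y)$ is a $(2C_R+1)$-approximation. It takes constant time once all distances to $Q_R$ are tabulated.

Let $Q_0$ contain one arbitrary character and all characters that occur in at least $|\mathcal X|/\ell^3$ members of $\mathcal X$. Mark the pairs that share any other character. There are at most $|\mathcal Y||\mathcal X|/\ell^2$ of them, and they can be listed by sorting. This gives $(I_0)$.

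Now assume $(I_j)$. Let $\mathcal U$ be the multiset of length-$\ell_{j+1}$ substrings of members of $\mathcal X$. For $u\in\mathcal U$, obtain $\bar u$ by cutting $u$ into blocks of length $\ell_j$ and replacing each by a nearest word of $Q_j$. Let $Q_{j+1}$ consist of $\bar u$ for $h^2/\eta^2$ random elements $u\in\mathcal U$.

The new invariant is automatic for $|w|>2\ell_{j+1}$. We treat each choice of integers $\theta,\ell'\in[0,2\ell_{j+1}]$ separately. Let $\mathcal W$ be the multiset of length-$\ell'$ substrings of members of $\mathcal Y$. Call $u$ *open* if
$$\mathrm{ED}(u,\bar u)\le C_j\theta\quad\text{and}\quad\rho_{j+1}(u)>C_{j+1}\theta.$$
Suppose that $u,w$ come from an unmarked pair and violate $(I_{j+1})$ with $\mathrm{ED}(u,w)=\theta$. Summing $(I_j)$ over the blocks of $u$ shows that $u$ is open. So it suffices to mark all pairs that contain an open $u$ and some $w\in\mathcal W$ with $\mathrm{ED}(u,w)\le\theta$.

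**Rounded Alignments.** Split $[0,\ell')$ evenly by a complete binary tree of depth $d=\log\ell_1+1$. Let $w_p$ be the part of $w$ at node $p$. At the leaves, $|w_p|\le\ell_j$.

A *label* at $p$ is a triple $(i,i',r)$ with $0\le i\le i'\le\ell_{j+1}$ and $|i'-i-|w_p||\le r$. It is *true* for $(u,w)$ if $\mathrm{ED}(u[i..i'),w_p)\le r$. The root has the label $(0,\ell_{j+1},\theta)$. If this triple is not a label, there is nothing to mark.

Let $s=\max(1,\lfloor r/d\rfloor)$. A *split* of $(i,i',r)$ is a pair of labels $(i,i'',r_1)$ and $(i'',i',r_2)$ at the children $p_1,p_2$ such that

* $i''$ equals $i+|w_{p_1}|+as$, clipped to $[i,i']$, for an integer $|a|\le2d+1$;
* $r_1,r_2$ are multiples of $s$ with $r_1+r_2\le(1+4/d)r$.

A label has $O(d^3)$ splits. A true label has a split into true labels: round the optimal midpoint and then round both costs up, which adds at most $4(s-1)\le4r/d$. In any labeling of the whole tree by splits, the leaf budgets sum to at most $e^4\theta\le55\theta$.

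A *feature* is a substring, of length at most $(R+1)\ell_j$, of a concatenation of $R+2$ words of $Q_j$. There are $\ell^{O(R)}=n^{o(1)}$ features.

Fix $u,u'\in\mathcal U$. Two labels $(i_1,i_2,r)$ and $(i_1',i_2',r')$ at a leaf are *compatible* if, for all features $\phi$,
$$|\mathrm{ED}(u[i_1..i_2),\phi)-\mathrm{ED}(u'[i_1'..i_2'),\phi)|\le r+r'.$$
Two labels at an internal node are compatible if they have splits that are compatible at both children. Call $u,u'$ *near* if their root labels are compatible.

**Claim 13.** *W.h.p., every open $u$ is near at most $\eta^2|\mathcal U|/2$ open elements.*

*Proof.* Let $u,u'$ be near, with $\mathrm{ED}(u',\bar u')\le C_j\theta$. Compatibility cuts them into pieces $u_i,u_i'$ with budgets $r_i,r_i'$. Cut $\bar u'$ into pieces $q_i$ with $\sum_i\mathrm{ED}(u_i',q_i)=\mathrm{ED}(u',\bar u')$.

If $q_i$ is a feature, then $\mathrm{ED}(u_i,q_i)\le\mathrm{ED}(u_i',q_i)+r_i+r_i'$. Otherwise $|q_i|>(R+1)\ell_j$. Since $|u_i|\le\ell_j+r_i$ and $|u_i'|\le\ell_j+r_i'$, we then have
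$$\mathrm{ED}(u_i,q_i)\le|q_i|+r_i\le(1+1/R)(\mathrm{ED}(u_i',q_i)+r_i')+r_i.$$
Summing gives $\mathrm{ED}(u,\bar u')\le C_{j+1}\theta$. The set of such $u'$ does not depend on the sample defining $Q_{j+1}$. If it has more than $\eta^2|\mathcal U|/2$ elements, then the sample hits it w.h.p., and $u$ is not open. ∎

**Flows.** A *history* starts at the root label and repeatedly chooses a split and then one child. A *flow* is a real vector $f$, of arbitrary signs, with a coordinate for each history $a$ and for each pair $(a,S)$, where $S$ is a split of the last label of $a$. At internal nodes we require
$$f(a)=\sum_Sf(a,S),\qquad f(a,S,\mathrm{left})=f(a,S,\mathrm{right})=f(a,S).$$
Let $\mathrm{val}(f)$ be the value at the empty history. The flows form a subspace $\mathcal F\subseteq\mathbb R^D$ with $D=2^{O(d\log d)}=n^{O(c_1)}$, and this subspace does not depend on $u$ or $w$. If $\mathrm{ED}(u,w)\le\theta$, then a true labeling gives a $0/1$ flow $f^*$ with $\mathrm{val}(f^*)=1$ and $\|f^*\|^2\le8\ell$.

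Let $u\ne u'$ be open and not near. Consider two histories that end in incompatible labels at an internal node. For every pair of splits there is a child at which the labels are again incompatible. Hence, for all flows $f,f'$,
$$f(a)f'(a')=\sum_{S,S'}f(a,S,\mathrm{child})\,f'(a',S',\mathrm{child}).$$
Iterating from the root gives a set $G$ of pairs of histories, ending in incompatible labels at a common leaf, such that
$$\mathrm{val}(f)\,\mathrm{val}(f')=\sum_{(a,a')\in G}f(a)f'(a').$$
For each pair in $G$, fix a feature $\phi$ witnessing the incompatibility. Make all these choices once for the unordered pair $\{u,u'\}$.

Now fix $w$. Let $(a,a')\in G$ end at the leaf $p$, and let $(i,i',r)$ be the last label of $a$. Let $I$ indicate that $|\mathrm{ED}(u[i..i'),\phi)-\mathrm{ED}(w_p,\phi)|>r$. Define $I'$ likewise for $u'$ and $a'$. At least one of $I,I'$ equals $1$.

Let $T_w(u,u')$ be the $D\times D$ matrix with entry $I(1-I'/2)$ at each $(a,a')\in G$ and zeros elsewhere. Since $I(1-I'/2)+I'(1-I/2)=1$,
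$$f^\top T_w(u,u')f'+f'^\top T_w(u',u)f=\mathrm{val}(f)\,\mathrm{val}(f').\tag{3}$$
For all other pairs $u,u'$ put $T_w(u,u')=0$. A true label has $I=0$, so the flow $f^*$ of a close pair $(u,w)$ satisfies
$$f^{*\top}T_w(u,u')=0\quad\text{for all }u'.\tag{4}$$

**The Filter.** Let $\Pi$ be the orthogonal projection onto $\mathcal F$. Let $e(u)\in\mathcal F$ represent the functional $\mathrm{val}$ if $u$ is open, and let $e(u)=0$ otherwise. Draw $u_1,\dots,u_M\in\mathcal U$ independently, with $M=D^2/\eta^2$. For each $w$, choose $b_1,\dots,b_M\in\mathbb R^D$ minimizing
$$\mathbb E_u\|Z_w(u)\|^2+\frac{\eta^2}M\sum_i\|b_i\|^2,\qquad\text{where}\quad Z_w(u)=e(u)-\frac1M\sum_i\Pi\,T_w(u,u_i)\,b_i.\tag{5}$$

**Claim 14.** *If $u$ is open and $\mathrm{ED}(u,w)\le\theta$, then $\|Z_w(u)\|^2\ge1/(8\ell)$. For each $w$, the minimum in (5) has expectation at most $3\eta$.*

*Proof.* By (4), $\langle Z_w(u),f^*\rangle=1$. This gives the first statement.

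For the second, consider functions $b:\mathcal U\to\mathcal F$ with inner product $\mathbb E_u\langle b(u),b'(u)\rangle$. Define $(\mathbf Tb)(u)=\mathbb E_{u'}\Pi T_w(u,u')b(u')$. By Claim 13, at most an $\eta^2$-fraction of all pairs are open and either near or equal. Thus (3) and Cauchy–Schwarz give
$$\langle b,\mathbf Tb\rangle\ge\tfrac12\langle b,e\rangle^2-\tfrac\eta2\|b\|^2.$$
So $\mathbf T+\eta$ is invertible. Let $b$ solve $(\mathbf T+\eta)b=e$. Then
$$\langle b,e\rangle\ge\tfrac12\langle b,e\rangle^2+\tfrac\eta2\|b\|^2,$$
which implies $\|b\|^2\le1/\eta$ and $\|e-\mathbf Tb\|^2=\eta^2\|b\|^2\le\eta$.

Take $b_i=b(u_i)$. The average in (5) is an unbiased estimate of $\mathbf Tb$ with variance at most $D^2\|b\|^2/M\le\eta$. The penalty term has expectation at most $\eta$. ∎

**Evaluating the Filter.** Each entry of $T_w(u,u_i)$ depends on $w$ only through a single value $\mathrm{ED}(w_p,\phi)$. It is therefore linear in the indicators $[\mathrm{ED}(w_p,\phi)=a]$. Hence $Z_w(u)=A_u\omega_w$, where the matrix $A_u$ does not depend on $w$. The vector $\omega_w$ consists of a constant $1$ and the products of these indicators with the entries of the $b_i$. Its dimension is $n^{O(c_1)}$.

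Each $A_u$ can be computed in time $n^{O(c_1)}$. Given $\mathbb E_uA_u^\top A_u$, the same holds for each $\omega_w$, because (5) is a least-squares problem. For small $c_1$, this work and all other work on single strings is $O(|\mathcal Y||\mathcal X|)$ in total, since both lists have size at least $z$.

Partition $\mathcal U$ into groups of size $\ell^8$. For each group $\mathcal G$ and each $w$, compute
$$\sum_{u\in\mathcal G}\|Z_w(u)\|^2=\Big\langle\sum_{u\in\mathcal G}A_u^\top A_u,\ \omega_w\omega_w^\top\Big\rangle.$$
This is a matrix product with inner dimension $n^{O(c_1)}$ and outer dimensions at least $\sqrt z$. The penalty in (5) keeps all entries polynomially bounded, so $O(\log n)$ bits give negligible error. By Coppersmith's theorem the product takes time $\widetilde O(|\mathcal U||\mathcal W|/\ell^8)$.

Whenever a sum is at least $1/(16\ell)$, mark the at most $\ell^8$ corresponding pairs $(y,x)$. By Claim 14 this marks all required pairs, and it marks $O(\ell^9\eta|\mathcal U||\mathcal W|)=O(|\mathcal Y||\mathcal X|/\ell^5)$ pairs in expectation. Summing over the $O(R\ell^2)$ choices of $j,\theta,\ell'$ proves Lemma 8. ∎

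### 4.3 Long Lists

We prove Lemma 11. Write $\theta_0$ for the threshold of the batch. Choose admissible lengths $L=L_0<\dots<L_J=\ell$ with $J=O(h_2)$ and consecutive ratios at most $H^2$. *Level $j$* consists of the nodes of length $L_j$. In this subsection, children are taken between consecutive levels.

Put $\alpha'=\max(\alpha,c_0)$ and $C=10c_0\alpha'$. Let $\tau$ be the least power of two that is at least $(2C+2)\theta_0$.

**Pivots.** The *pool* of $(v,\theta)$ is the second list of $\mathrm{Sub}(v,\theta)$. For every $v$ and every power of two $\theta\in[1,K]$, draw $h^2H^8$ random *pivots* from this pool. The pools for $\theta\le1$ all coincide. Each node gets at most $H^9$ pivots.

For $y\in\mathcal Y$, let $p_v(y)$ be the pivot of $v$ that minimizes the slow estimate $\tilde d(y_v,\cdot)$, and let $\rho_v(y)$ be this minimum. W.h.p., for all $y,v,\theta$:

> $(*)$ If $\rho_v(y)\ge C\theta/2$, then at most an $H^{-8}$-fraction of the pool of $(v,\theta)$ is within distance $4\alpha'\theta$ of $y_v$.

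Indeed, otherwise some pivot is within that distance, and $\rho_v(y)\le4c_0\alpha'\theta<C\theta/2$.

For the analysis, define $D_v(y)=\rho_v(y)$ on level $0$. On higher levels, define $D_v(y)=\min(\rho_v(y),\sum_iD_{v_i}(y))$, where the $v_i$ are the children of $v$. We run two procedures and accept a pair if either does.

**The Dense Case.** Apply Lemma 5 with leaves of length $L$. At the nodes of all levels, let $(v,\theta,\sigma)$ pass if
$$\rho_v(y)+\tilde d(p_v(y),x_{v,\sigma})\le4c_0\theta.$$
By the triangle inequality, accepted pairs have distance $O(\tau)=O(\alpha\theta_0)$.

Suppose that $\mathrm{ED}(y,x)\le\theta_0$ and $D_{\mathrm{root}}(y)\le2C\theta_0$. Take the cover attaining $D_{\mathrm{root}}(y)$, with shifts $\sigma_v$ and with $a_v=\rho_v(y)+c(v)$. For $\theta\ge a_v$, the left side of the test at $\lfloor\sigma_v\rfloor_\theta$ is at most $\rho_v+c_0(\rho_v+2c(v)+2\theta)\le4c_0\theta$. So the pair is accepted.

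Each distance to a pivot involves a member of only one list. By Lemma 5(3), these distances take time $H^{13}(|\mathcal Y|+|\mathcal X|)\ell$ in total. The sampling takes time $O(HV/L)$. Both terms are $O(V/H)$.

**The Sparse Case.** The procedure $\mathrm{List}(v,\theta)$ returns, for each $y$, a list of pool elements $(x,\sigma)$.

* On level $0$, it solves $\mathrm{Sub}(v,\theta)$ and lists the accepted elements.
* On higher levels, for every child $v_i$ and every power of two $\theta'\in[\theta/(8JH^2),\theta]$, it calls $\mathrm{List}(v_i,\theta')$ independently with probability $\min(1,h^2\theta'/\theta)$. For each returned $(x,\sigma')$, it considers the $O(1)$ shifts $\sigma\in\Gamma_\theta$ within $3\theta$ of $\sigma'$. It lists $(x,\sigma)$ if $\tilde d(y_v,x_{v,\sigma})\le4c_0\theta$.
* In both cases, any list containing more than an $H^{-8}$-fraction of the pool is emptied.

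We accept $(y,x)$ if $\mathrm{List}(\mathrm{root},\theta_0)$ lists $(x,0)$ for $y$. Listed elements are within distance $4\alpha'\theta$ of $y_v$, so accepted pairs have distance $O(\alpha\theta_0)$.

Fix a pair and an optimal alignment, and put $C_j=C(1+j/J)$. For $v$ on level $j$, call $(v,\theta)$ *due* if
$$c(v)\le\theta\quad\text{and}\quad D_v(y)\ge C_j\max(c(v),\theta/2).$$
For a close pair not covered by the dense case, $(\mathrm{root},\theta_0)$ is due. The following claim thus completes the correctness proof.

**Claim 15.** *If $(v,\theta)$ is due, then w.h.p. $\mathrm{List}(v,\theta)$ lists $(x,\lfloor\sigma_v\rfloor_\theta)$ for $y$.*

*Proof.* Since $\rho_v\ge D_v\ge C\theta/2$, property $(*)$ shows that the list is not emptied. The element in question is within distance $4\theta$ of $y_v$, so it is listed whenever it is considered. This settles level $0$.

On level $j>0$,
$$\sum_i\big(D_{v_i}-C_{j-1}c(v_i)\big)\ge(C_j-C_{j-1})\max(c(v),\theta/2)\ge\frac{C\theta}{2J}.$$
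For each child with a positive summand, let $\theta_i$ be the largest power of two not exceeding $\min(\theta,2D_{v_i}/C_{j-1})$. Either $\theta_i=\theta$, or $\theta_i>D_{v_i}/C_{j-1}>c(v_i)$. Hence $(v_i,\theta_i)$ is due, and $\sum_i\theta_i\ge\theta/(4J)$.

The values below $\theta/(8JH^2)$ contribute at most $\theta/(8J)$. So w.h.p. some due $(v_i,\theta_i)$ is called. By induction it returns $(x,\lfloor\sigma_{v_i}\rfloor_{\theta_i})$. This shift is within $c(v)+2\theta\le3\theta$ of $\lfloor\sigma_v\rfloor_\theta$. ∎

Assign to a call the volume of $\mathrm{Sub}(v,\theta)$. Since $|\Gamma_{\theta'}|=O(\theta/\theta')|\Gamma_\theta|$, the expected total volume grows by a factor $O(h^3)$ per level. It therefore stays below $2^{O(h_2^2)}V$, which bounds the overhead.

Scanning the answers on level $0$ takes a $1/L$-fraction of that volume. Checking the output of a call of volume $V'$ at its parent takes time $O(H^{-8}\cdot H^2\cdot H^2)V'$. The three factors are the list size, the length ratio and the cost of a slow estimate. The total is $O(V/H)$, which proves Lemma 11. ∎

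### 4.4 Growing the Lists

We prove Lemma 12. Put $u=\theta/g^2\ge z^8$, and let $\tau=O(\theta)$ be a sufficiently large power of two. In this subsection, *level $i$* consists of the nodes of length $\ell/g^{8i}$, for $0\le i\le A$. Children are taken between consecutive levels, and level $A$ consists of the leaves.

For each pair $(y,x)$, each node $v$ and each $\sigma\in\Gamma_u$, we compute an upper bound $\mathrm{Br}(v,\sigma)$ on $\mathrm{ED}(y_v,x_{v,\sigma})$. At a leaf it is the coarse estimate of Lemma 10.

**Bridges.** Let $v$ be internal, and number the boundaries of its children $0,\dots,g^8$. Compute coarse estimates of $\mathrm{ED}(y_I,x_{I,s})$ for all intervals $I$ between two boundaries and all $s\in\Gamma_u$.

Fix $\sigma$. A *wave* is a pair $(s,b)$ with $s\in\Gamma_u$ and $b\le\tau$ a multiple of $u$. It stores the furthest boundary reached at shift $s$ and cost $b$. Initially only $(\sigma,0)$ is present, at boundary $0$. Process the waves by increasing $b$. From the stored boundary, try the following moves, rounding their costs up to positive multiples of $u$.

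* Change the shift to any $s'\in\Gamma_u$, at cost $|s-s'|$.
* Advance to any later boundary, paying the coarse estimate.
* Advance by one child, paying the slow estimate.

Let $\mathrm{Br}(v,\sigma)$ be the least $b$ such that $(\sigma,b)$ reaches the last boundary, or $\infty$ if there is none. It is an upper bound by Proposition 3(b).

There are $O(g^2)$ choices of $\sigma$ and $O(g^4)$ waves for each. So a node needs $O(g^6)$ slow estimates on length $|v|/g^8$, and $O(g^{18})$ coarse estimates. This takes time $O(|v|H^2/g^2)$ per node and $O(\ell/H)$ per pair.

**Tests.** Apply Lemma 5 with $m$ leaves. At a leaf, for $\theta'<8A\theta/g$, answer the tests by $\mathrm{Sub}(v,\theta')$. In all other cases with $\theta'\ge u$, let $(v,\theta',\sigma)$ pass if $\mathrm{Br}(v,\sigma')\le\theta'$ for some $\sigma'\in\Gamma_u$ within $\theta'$ of $\sigma$.

Passing tests have distance $O(\alpha\theta')$. Every subbatch has $\theta'\ge\tau/m$ and $|\Gamma_{\theta'}|\ge g/A\ge H^{15}$. The sampling itself takes time $n^{o(1)}$ per pair. It remains to show that close pairs are accepted.

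**Close Pairs.** Let $\mathrm{ED}(y,x)\le\theta$. Call a leaf *heavy* if $c(v)>\theta/g$, and call its ancestors heavy too. There are fewer than $g$ heavy leaves. Let $S_i$ be the total cost of the heavy nodes on level $i$. Then $\theta\ge S_0\ge\dots\ge S_A\ge0$, so some $i<A$ has $S_i-S_{i+1}\le\theta/A$.

Use the cover consisting of the heavy nodes on level $i$ and all leaves outside them, with shifts $\sigma_v$.

For a leaf in this cover, take $a_v=c(v)$. The tests answered by subbatches pass as in Lemma 6. The others pass because $\mathrm{Br}(v,\lfloor\sigma_v\rfloor_u)\le A(2\theta/g+3u)\le8A\theta/g$.

Now let $v$ be a heavy node on level $i$. Suppose that it has $n_v\ge1$ heavy children and that its other children have total cost $d_v$. Cut $v$ into at most $3n_v$ segments, each a heavy child or a maximal run of other children. We follow these segments by waves. On reaching a segment $I$, we maintain a wave with shift $s=\lfloor\sigma_I\rfloor_u$ whose boundary is at or after the start of $I$.

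If the boundary is before the end of $I$, advance to that end. For a heavy child, use the slow estimate, at cost $O(c(I)+u)$. For a run, use the coarse estimate. By Proposition 3(a) and (c), the remaining suffix of $I$ has distance at most $2c(I)+2u$ at shift $s$, so this costs $O(A(c(I)+u))$. In every case, then change to the shift of the next segment, at cost at most $c(I)+u$. At the end, return to the initial shift, at cost at most $c(v)+u$. Therefore
$$\mathrm{Br}(v,\lfloor\sigma_v\rfloor_u)\le a_v:=O(c(v)+Ad_v+Aun_v),$$
where we may take $a_v\ge u$. All required tests at $v$ pass.

Finally, $\sum_vd_v=S_i-S_{i+1}\le\theta/A$ and $\sum_vn_v\le g$. Hence $\sum_va_v+\mathrm{jump}=O(\theta)$ with an absolute constant, and we choose $\tau$ to exceed this. This proves Lemma 12. ∎

### 4.5 Main Theorem

*Proof of Theorem 1.* Round $k$ up to a power of two and run Algorithm 1 on the single pair. The padding of $n$ costs a factor $B_*$, which is negligible below.

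The hypotheses of the lemmas hold. Since $m=n^{o(1)}$, the thresholds stay above $z^9$ throughout Step 1. After it, both lists have size at least $H^{15}$. By (1), one list has size at least $z^3$ after Step 2, and the other has size at least $z^2/g\ge z$ after Step 3.

There are five reductions and one application of Lemma 8 with $R=1$. Each loses an absolute constant factor, so the gap is an absolute constant.

By (2), the expected total volume after any step is at most
$$n\cdot H(m)^2\cdot2^{O(h_2^2)}\cdot H(g)=n^{1+o(1/h_2)}.$$
On a batch of volume $V$, Lemmas 11 and 12 take time $O(V/H)$. Lemma 9 in Step 3 takes time $\widetilde O(V/H^{15}+V/z)$. Step 4, Step 5 and trivial batches take time $\widetilde O(H(g)V/\ell_1)$. As $H\ge\ell_1=n^{\Omega(1/h_2)}$, the expected total time is $n^{1-\Omega(1/h_2)}$.

To obtain a worst-case bound, restart whenever twice the expected time bound is exceeded, at most $O(\log n)$ times. ∎

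*Proof of Corollary 2.* Pad the shorter string with a fresh symbol, which changes the distance by at most a factor of $2$. Lemma 9 computes the distance in time $O(n)$ if it is at most $\sqrt n$. Otherwise apply Theorem 1 with $\varepsilon=1/2$ to all powers of two $k\in[\sqrt n,2n]$, and return $C$ times the least accepted $k$. These calls take time $o(n)$ in total. ∎

## A The Sampling Lemma

We prove Lemma 5. In this appendix, children are those of the $B$-ary tree.

### A.1 States

For a probe node $v$, let $\lambda_v(\sigma)$ be the least power of two $\theta\in[\tau/m,2K]$ such that $(v,\theta',\lfloor\sigma\rfloor_{\theta'})$ passes for all $\theta'\in[\theta,K]$. For other nodes, let $\lambda_v=2K$.

A *state* is a pair $q=(s,s')$ of integers in $[-K,K]$. Distances between states are in the $\ell_1$-norm. Define
$$f_v(s,s')=\min_\sigma\big(\lambda_v(\sigma)+|s-\sigma|+|s'-\sigma|\big),$$
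$$F_v(s,s')=\min\Big(f_v(s,s'),\ \min_{s=s_0,\dots,s_B=s'}\sum_{i=1}^BF_{v_i}(s_{i-1},s_i)\Big),$$
with $F_v=f_v$ at the leaves. Both functions are 1-Lipschitz and lie between $\max(|s-s'|,\tau/m)$ and $4K$.

The value $F_{\mathrm{root}}(0,0)$ is the minimum of $\sum_j\lambda_{v_j}(s_j)+\mathrm{jump}$ over all covers by nodes. Under the hypothesis of Lemma 5(1) it is at most $3\tau$. If it is at most $10\tau$, then rounding the shifts gives the conclusion of Lemma 5(2). It suffices to distinguish these two cases.

Reading $(v,\theta)$ for all $\theta\ge\Delta$ determines $\max(\lambda_v,\Delta)$. After that, $f_v$ can be evaluated within $\pm\Delta$ in polylogarithmic time, using one predecessor search per scale.

### A.2 Multilevel Summation

A *$(\Delta,\delta)$-estimate* of $a\ge0$ is a number within $\Delta+\delta a$ of $a$. Here $\Delta$ and $\delta\le1/8$ are powers of two. Throughout, $\tau/\Delta$ and $1/\delta$ stay below $2^{O(h)}$, and $\mathrm{poly}(h)$-bit arithmetic has negligible error. The *weight* of such an estimate is $\tau/(\Delta\delta^3)$.

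**Lemma 16 (Summation).** *Let $a_1,\dots,a_d\in[0,4K]$, where $d\ge2$ is a power of two, and let $\lambda\ge h_2$. Suppose that $(\Delta',\delta')$-estimates $a_i(\Delta',\delta')$ are fixed for all parameters. One can request a random set of them, independently of their values, and compute a $(\Delta,\delta)$-estimate of $S=\sum_ia_i$ with probability $1-e^{-\lambda}$. For each $i$, the expected requested weight is $O(\lambda\log^3d)\cdot\tau/(\Delta\delta^3)$.*

*Proof.* Let $C$ be a large constant power of two, and let $u_0=\Delta/(Cd)$. For powers of two $u\in[u_0,8K]$, put $\psi_u(a)=\min(\max(a-u,0),u)$. Then $\sum_u\psi_u(a_i)$ is within $u_0$ of $a_i$.

For $\delta'=\frac18,\frac1{16},\dots,\max(\delta/C,u_0/(8u))$, put
$$y_i(u,\delta')=\psi_u(a_i(\delta'u,\delta')).$$
This equals $\psi_u(a_i)$ unless $u/2\le a_i\le3u$, in which case its error is at most $4\delta'u$.

Put $y_i(u,\frac14)=0$ and consider the differences $y_i(u,\delta')-y_i(u,2\delta')$. Each has absolute value at most $12\delta'u$ and vanishes unless $a_i\ge u/2$. By telescoping, their total differs from $S$ by $O(du_0+\delta S/C)\le(\Delta+\delta S)/2$.

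Let $Y=C'\lambda\log^2d$, with $C'$ large in terms of $C$. Evaluate each difference independently with probability
$$p=\min\big(1,\ Y(\delta'u/\Delta)(\delta'/\delta)^2\big),$$
and return the sum of the evaluated differences, each divided by its probability.

A class $(u,\delta')$ with $p<1$ has $u_0/8\le\delta'u\le\Delta$. So there are $O(\log d)$ such classes for each $\delta'$. Each has at most $2S/u$ nonzero terms. The reweighted terms have size $O(\Delta(\delta/\delta')^2/Y)$, and their total variance is $O(\delta S\cdot\Delta\cdot(\delta/\delta')/Y)$. Apply Bernstein's inequality to each of the $\mathrm{poly}(h)$ classes. Summing geometrically over $\delta'\ge\delta/C$ bounds the total deviation by
$$O_C\big(\log d\sqrt{\lambda/Y}\big)(\Delta+\delta S)\le(\Delta+\delta S)/2.$$

Each evaluated difference makes at most two requests. For fixed $i$, a class with $\delta'u\le\Delta$ has expected weight $O(Y\tau/(\Delta\delta^2\delta'))$. These sum to $O(Y\log d)\,\tau/(\Delta\delta^3)$. The classes with $\delta'u>\Delta$ contribute a double geometric series of total $O(\tau/(\Delta\delta^3))$. ∎

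### A.3 An Initial Table

We start from the tree distance of [AKO10]. Let $w$ range over the at most $B_*$ nearest probe nodes strictly below $v$, and set
$$\mathrm{TD}_v(s)=\min\Big(f_v(s,s),\ \sum_w\min_{s'}\big(\mathrm{TD}_w(s')+2|s-s'|\big)\Big).$$
At a leaf only the first term is present.

By induction, $\mathrm{TD}_v(s)\ge F_v(s,s)$. Conversely, $\mathrm{TD}_v(s)\le(2+2hB_*)F_v(s,s)$. To see this, take an optimal solution for $F_v(s,s)$. If it stops at a node that is not a probe node, then it costs at least $2K\ge f_v(s,s)$. Otherwise give every node its starting shift. The stopping costs at most double, and each shift penalty is at most twice the cost of the parent.

A *call* $(v,\Delta,\delta)$ computes $(\Delta,\delta)$-estimates of all values $\mathrm{TD}_v(s)$. For $\Delta\ge4K$ it returns zero. Otherwise, since $\mathrm{TD}_v$ is $2B_*$-Lipschitz, it suffices to treat $O(B_*K/\Delta)$ shifts. For these, apply Lemma 16 with $\lambda=O(h)$ and one common set of requests. The requests are recursive calls. The inner minimum preserves their error bounds and is computed by two sweeps.

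The expected weight per node grows by $\mathrm{poly}(h)$ between consecutive probe levels. Overall it grows by at most $m^{O(1/h_2)}\mathrm{poly}(h)$.

For each $v$ and each power of two $b\in[\tau/m,8K]$, fix coins for a call $(v,b,\frac18)$, and let $E_b$ be its output. Define $S_v(s,s')=4b$, where $b$ is minimal such that
$$E_{b'}(s)+|s-s'|\le2b'\quad\text{for all }b'\ge b.$$
W.h.p. this lies between $\mathrm{TD}_v(s)+|s-s'|$ and $16$ times that value. Thus, for a power of two $P=\Theta(hB_*)$,
$$F\le S\le PF.$$
The calls with $b\ge\Delta$ either determine $S_v(q)$ or show that $S_v(q)\le4\Delta$. We make calls only when they are needed, and from now on we regard $S$ as fixed. Note that $P$ exceeds every fixed power of $h$, while $\log P=O(h_2^2)$.

### A.4 Online Prediction

We use the prediction rule of Steinhardt and Liang [SL14].

**Lemma 17 (Prediction).** *Let $z_0\ge z_1\ge\dots\ge z_T$ be functions from a finite set $\mathcal P$ to $[0,Z]$, each with $\max z_t-\min z_t\le\rho\le Z$. There are distributions $\pi_t$, depending only on $z_0,\dots,z_{t-1}$ and on $\rho,Z$, such that for every $p\in\mathcal P$,*
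$$\sum_{t=1}^T\mathbb E_{\pi_t}z_t\le\sum_{t=1}^Tz_t(p)+(4\ln|\mathcal P|+1)\sqrt{\rho Z}.$$

*Proof.* Fix $p_0\in\mathcal P$ and subtract $z_t(p_0)$ from each $z_t$. The differences $d_t=z_t-z_{t-1}$ then satisfy $|d_t|\le2\rho$ and $\sum_t|d_t|\le2Z$. Put
$$\eta=\frac1{4\sqrt{\rho Z}},\qquad G_t=\sum_{1\le s\le t}(z_s+\eta d_s^2),\qquad\pi_t\propto e^{-\eta(G_{t-1}+z_{t-1})}.$$
Let $W_t=\sum_pe^{-\eta G_t(p)}$. Using $e^{-x-x^2}\le1-x$ for $|x|\le\frac12$ and Jensen's inequality,
$$\frac{W_t}{W_{t-1}}=\frac{\mathbb E_{\pi_t}e^{-\eta d_t-\eta^2d_t^2}}{\mathbb E_{\pi_t}e^{\eta z_{t-1}}}\le e^{-\eta\mathbb E_{\pi_t}z_t}.$$
The claim follows from $W_0=|\mathcal P|$, $W_T\ge e^{-\eta G_T(p)}$ and $\sum_td_t^2\le4\rho Z$. ∎

The rule is stable, even for inputs that are not monotone or not bounded by $Z$. Suppose that its inputs change by at most $e$ and still have range at most $\rho$. Then the exponents change by $O(\eta Te)$. Since $\eta\rho\le1$, the expectation of any function of range $\rho$ changes by $O(Te)$.

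### A.5 Improving the Table

We now define exact tables. Section A.7 estimates them.

An *entry* at an internal node $v$ consists of a power of two $b$ and a state $(s,s')\in\Gamma_{b/P}^2$ with $|s-s'|\le4b$. Its *box* is $\Gamma_{b/P}\cap[s-4b,s+4b]$. A *path* is a sequence $s=s_0,\dots,s_B=s'$ in the box. There are at most $(9P)^B$ paths. For a table $U$, put
$$\widetilde U_i(q)=\min_{q'\in\mathrm{box}^2}\big(U_{v_i}(q')+|q-q'|\big),\qquad\mathrm{cost}_U(s_0,\dots,s_B)=\sum_i\widetilde U_i(s_{i-1},s_i).$$
The functions $\widetilde U_i$ are 1-Lipschitz. If $U\ge F$, then every path costs at least $F_v(s,s')$.

A *band of width $w$* is a nonempty set of paths whose interior points lie within $wb$ of fixed centers. Costs within a band differ by at most $\rho=4Bwb$. The *wide* band contains all paths and has width $4$.

A *phase* starts from a table $U^0$ with $F\le U^0\le\min(f,rF)$, for a known $r\ge B$. It has $T=\lceil h^{0.99}\rceil$ rounds, each defined from the leaves upwards. For each entry and each of its bands, run Lemma 17 on $z_t=\mathrm{cost}_{U^t}$ with $Z=18rb$.

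Let $U^t_v(q)$ be the minimum of $U_v^{t-1}(q)$ and the *options*
$$\mathbb E_{\pi_t}\mathrm{cost}_{U^t}+|q-\hat q|.$$
Here $b$ ranges over $[S_v(q)/P,\,2S_v(q)]$, the state $\hat q$ is $q$ rounded down to $\Gamma_{b/P}$, and $\pi_t$ belongs to a band of the entry $(b,\hat q)$, if this entry exists. All these tables are at least $F$. Let $\bar U$ be the average of $U^1,\dots,U^T$. Then $U^T\le\bar U$.

**The Witness Tree.** Suppose that $\mu=F_v(q)<f_v(q)$. Take $b\in[\mu,2\mu)$. Round an optimal sequence of shifts down to $\Gamma_{b/P}$. This gives a path of the entry $(b,\hat q)$, the *witness path*. Its states $q_i$ have costs $\mu_i=F_{v_i}(q_i)$ with $\sum_i\mu_i=(1\pm O(B/P))\mu$.

Continue at the children, and stop wherever $F=f$. We call the result the *witness tree*. If its root has cost $\mu_0$, then each antichain has total cost at most $(1+o(1))\mu_0$. All nodes together have total cost at most $2h\mu_0$.

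Consider a band of width $w$ containing the witness path. All its paths initially cost at most $2rb+\rho\le Z$, so Lemma 17 applies. An average of minima is at most the minimum of the averages. Therefore every path $p$ in the band satisfies
$$\bar U_v(q)\le\mathrm{cost}_{\bar U}(p)+h^{-0.97}\sqrt{rw}\,\mu,\tag{6}$$
provided that $w\ge1/h$. Here we used $B^{3/2}\log P/T=o(h^{-0.97})$ and absorbed $|q-\hat q|\le2b/P$.

**The First Pass.** Start from $\min(f,S)$ with $r=P$, and use only wide bands. Summing (6) over a witness tree gives
$$\bar U\le(2+4h^{0.03}\sqrt r)F\le5h^{0.03}\sqrt r\,F.$$
After $O(\log\log P)=O(h_3)$ phases, the ratio is at most $r_*=h^{0.07}$. Run one more phase, with $r=r_*$, and let $\bar U$ be its average. Section A.7 provides a fixed table $L$ with
$$\bar U\le L\le(1+1/P)\bar U.$$

### A.6 Narrow Bands

Fix an entry, and compute path costs from the table $\max(L,8b/P)$. Let $\Lambda$ be the least cost of a path. For real $\sigma$, let $\Phi_j(\sigma)$ be the minimum, over prefixes $s_0,\dots,s_j$, of the prefix cost plus $|s_j-\sigma|$. This function is 1-Lipschitz.

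Put $a=(s'-s)/\Lambda$, so that $|a|\le1$. If $|a|\le\frac12$, let $\gamma_j$ be the unique solution of
$$\gamma_j=s+a\,\Phi_j(\gamma_j).$$
The *narrow* band has centers $\gamma_j$ and width $w=h^{-1/4}$. We omit it if it is empty or if $|a|>\frac12$.

The *second pass* is a single phase. It starts from $\min(f,L)$ with $r=2r_*$ and uses both bands.

**Lemma 18 (Accuracy).** *The second pass ends with a table that is at most $(2+o(1))F$.*

*Proof.* Fix a witness tree of cost $\mu_0$, and put $\xi=h^{-0.97}\sqrt{r_*}=h^{-0.935}$. At a node $v$ with state $(s,s')$, let $\mu_v$ and $L_v$ be the values of $F$ and $L$, and let $\nu_v=s'-s$. At an internal node, let $s_0,\dots,s_B$ be the witness path. Index the children by $i$ and put $\Sigma_v=\sum_iL_i$.

*The witness path is almost optimal for $L$.* Apply (6) to the last phase of the first pass and a path attaining $\Lambda$. Together with the definition of $\Lambda$, this gives
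$$L_v\le\Lambda+O(\xi\mu_v),\qquad\Lambda\le\Sigma_v+O(\xi\mu_v).\tag{7}$$
Thus $|\Sigma_v-\Lambda|\le\Sigma_v-L_v+O(\xi\mu_v)$. The differences $\Sigma_v-L_v$ telescope. Since $h\xi\le r_*$,
$$\sum_v|\Sigma_v-\Lambda|=O(r_*\mu_0).\tag{8}$$

*The ratios vary little.* Let $y$ stand for $\nu$ or $L$, and put $\bar y=\sum_iy_i/\sum_i\mu_i$. In both cases $|y_v|\le2r_*\mu_v$ and $|\sum_iy_i|\ge|y_v|-O(\xi\mu_v)$. Hence
$$\sum_i\mu_i\Big(\frac{y_i}{\mu_i}-\bar y\Big)^2=\sum_i\frac{y_i^2}{\mu_i}-\frac{(\sum_iy_i)^2}{\sum_i\mu_i}\le\sum_i\frac{y_i^2}{\mu_i}-\frac{y_v^2}{\mu_v}+O(r_*\xi\mu_v).$$
Over the whole tree this sums to $O(r_*^2\mu_0)$. By Cauchy–Schwarz,
$$\sum_v\sum_i|y_i-\bar y\mu_i|=O(r_*\sqrt h\,\mu_0).\tag{9}$$

*The witness path stays near the centers.* Let
$$e_v=\max_{0<j<B}|s_j-s_0-a\Phi_j(s_j)|.$$
The witness prefix gives an upper bound on $\Phi_j(s_j)$. Joining a minimizing prefix to the witness suffix gives a path, which costs at least $\Lambda$. Together these show
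$$\Big|\Phi_j(s_j)-\sum_{i\le j}L_i\Big|\le|\Sigma_v-\Lambda|+O(\xi\mu_v).$$
Put $a'=(s_B-s_0)/\Sigma_v=\bar\nu/\bar L$. Then $|a'|\le1$ and $|a-a'|\Sigma_v\le|\Sigma_v-\Lambda|$. Moreover,
$$\nu_i-a'L_i=(\nu_i-\bar\nu\mu_i)-a'(L_i-\bar L\mu_i).$$
Since $s_j-s_0=\sum_{i\le j}\nu_i$, we obtain
$$e_v\le\sum_i\big(|\nu_i-\bar\nu\mu_i|+|L_i-\bar L\mu_i|\big)+2|\Sigma_v-\Lambda|+O(\xi\mu_v).$$
By (8) and (9), $\sum_ve_v=O(r_*\sqrt h\,\mu_0)$.

*Summing the losses.* If $|a|>\frac12$, then (7) gives $L_v\le(2+o(1))\mu_v$. Cut the witness tree at such nodes. The second-pass values at the leaves of the remaining tree sum to at most $(2+o(1))\mu_0$.

At every remaining internal node, $|s_j-\gamma_j|\le2e_v$. So the narrow band contains the witness path unless $2e_v>w\mu_v$. These exceptional nodes have total cost $O(r_*\sqrt h\,\mu_0/w)$. Apply (6) with the wide band at the exceptional nodes and with the narrow band elsewhere. The total loss is
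$$O\big(h\xi\sqrt w+\xi r_*\sqrt h/w\big)\mu_0=O(h^{-0.06}+h^{-0.115})\mu_0=o(\mu_0).\qquad∎$$

### A.7 Estimating the Tables

Number the rounds of a pass consecutively, up to $T_*=O(h_3T)$. A *call* $(v,t,\Delta,\delta)$ builds a structure that, for each fixed $q$, returns a $(\Delta,\delta)$-estimate of $U^t_v(q)$ with probability $1-P^{-10}$. Calls with $\Delta\ge4K$ return zero.

All tables are at most $2S$. If $S_v(q)\le\Delta/2$, we may therefore answer zero. For the other states, only entries with $b\ge\Delta/(2P)$ matter, and there are $(K/\Delta)P^{O(1)}$ of them. The initial values and the centers require $f$, $S$ and, in the second pass, $L$. These are needed only at $v$ and its children, and only at scales at least $\Delta/P^{O(1)}$.

One *run* estimates the options of all these entries as follows.

1. For every child and every $t'<t$, call $(v_i,t',\Delta/P^3,\delta/P^3)$. From the answers, compute approximations of all distributions up to round $t$ and of all options before round $t$.
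2. Let $\hat\pi_t$ be the computed distribution of round $t$. Estimate $\sum_i\mathbb E_{\hat\pi_t}\widetilde U^t_i$ by Lemma 16, with parameters $(\Delta/4,\delta/4)$ and $\lambda=O(h_2)$. A request is a call to $v_i$ in round $t$. Taking minima and expectations preserves its error bound. All entries share one set of requests.

The answer for $q$ is the least of its estimated options and its initial value. The call returns the median of $O(\log P)$ independent runs.

**Correctness.** Fix $q$. Counting also the requests that are not made, a run depends on at most $P^3$ estimates at the children. Suppose that they are all correct.

Let $O_q$ be the exact value of one option. Then $b\le2S_v(q)\le2PO_q$, and all tables lie between $F$ and $2PF$. So in every round, every path of this entry costs at most
$$2P(O_q+16Bb)=O(BP^2O_q).$$
The path costs in Step 1 therefore have error $O(B/P)(\Delta+\delta O_q)$. By the stability noted after Lemma 17, the effect on the option is
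$$O(TB/P)(\Delta+\delta O_q)\le(\Delta+\delta O_q)/4.$$
Lemma 16 bounds the error of Step 2. Hence, with probability at least $0.9$, all options of $q$ receive $(\Delta,\delta)$-estimates, and then so does their minimum. The median reduces the failure probability to $P^{-10}$.

To define $L_v(q)$, estimate the rounds of the last phase of the first pass with $\Delta=S_v(q)/(8P^2)$ and $\delta=1/(8P)$. Take medians of $O(h)$ calls, average over the rounds, and divide by $1-1/(4P)$. The coins are fixed for each node and each value of $S_v(q)$. W.h.p. the resulting table has the required accuracy at all states.

Finally, estimate the last table of the second pass at the root, in state $(0,0)$, with $\Delta=\tau/8$ and $\delta=1/8$. Again take a median of $O(h)$ calls, and accept if it is at most $8\tau$. By Lemma 18, this distinguishes the two cases of Section A.1.

**Cost.** Which calls are made depends only on the coins. Give a call the weight $Q^t\tau/(\Delta\delta^3)$, where $Q=T_*P^{12}$. For each child, the calls of Step 1 have total weight at most that of the parent. By Lemma 16, all runs together multiply the expected weight by $h_2^{O(1)}$ per level.

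The tree has depth $O(\log m/h_2)$. So a call of weight $\omega$ causes expected weight at most $m^{O(h_3/h_2)}\omega$ at each descendant.

Access to $L$ or $S$ starts further calls, with independent coins and with total weight at most $Q^{T_*}P^{O(1)}\tau/\Delta$. Such accesses nest at most twice: the second pass uses $L$, and the first pass uses $S$. For a fixed target node, each access has at most $h$ possible starting ancestors.

Each call itself takes time $P^{O(B)}\tau/\Delta$ and reads $O(\tau/\Delta)$ tests. Since
$$Q^{O(T_*)}P^{O(B)}=2^{o(h^{0.995})},$$
the expected time and the expected number of tests read are at most $H(m)/2$ at every node, for large enough $c_H$. There are at most $2m$ nodes. This proves Lemma 5. ∎

## References

[AKO10] A. Andoni, R. Krauthgamer, K. Onak. Polylogarithmic approximation for edit distance and the asymmetric query complexity. FOCS 2010.

[AN20] A. Andoni, N. S. Nosatzki. Edit distance in near-linear time: it's a constant factor. FOCS 2020.

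[AO12] A. Andoni, K. Onak. Approximating edit distance in near-linear time. SIAM J. Comput., 2012.

[BCFK24] K. Bringmann, A. Cassis, N. Fischer, T. Kociumaka. Faster sublinear-time edit distance. SODA 2024.

[BCFN22] K. Bringmann, A. Cassis, N. Fischer, V. Nakos. Almost-optimal sublinear-time edit distance in the low distance regime. STOC 2022.

[BEK+03] T. Batu, F. Ergün, J. Kilian, A. Magen, S. Raskhodnikova, R. Rubinfeld, R. Sami. A sublinear algorithm for weakly approximating edit distance. STOC 2003.

[BI15] A. Backurs, P. Indyk. Edit distance cannot be computed in strongly subquadratic time (unless SETH is false). STOC 2015.

[CDGKS20] D. Chakraborty, D. Das, E. Goldenberg, M. Koucký, M. Saks. Approximating edit distance within constant factor in truly sub-quadratic time. J. ACM, 2020.

[Cop82] D. Coppersmith. Rapid multiplication of rectangular matrices. SIAM J. Comput., 1982.

[FFM00] M. Farach-Colton, P. Ferragina, S. Muthukrishnan. On the sorting-complexity of suffix tree construction. J. ACM, 2000.

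[Gil08] M. B. Giles. Multilevel Monte Carlo path simulation. Oper. Res., 2008.

[GKKS22] E. Goldenberg, T. Kociumaka, R. Krauthgamer, B. Saha. Gap edit distance via non-adaptive queries: simple and optimal. FOCS 2022.

[GKS19] E. Goldenberg, R. Krauthgamer, B. Saha. Sublinear algorithms for gap edit distance. FOCS 2019.

[GP71] R. L. Graham, H. O. Pollak. On the addressing problem for loop switching. Bell Syst. Tech. J., 1971.

[KS20] T. Kociumaka, B. Saha. Sublinear-time algorithms for computing & embedding gap edit distance. FOCS 2020.

[LMS98] G. M. Landau, E. W. Myers, J. P. Schmidt. Incremental string comparison. SIAM J. Comput., 1998.

[LV88] G. M. Landau, U. Vishkin. Fast string matching with $k$ differences. J. Comput. Syst. Sci., 1988.

[MR26] X. Mao, A. Rubinstein. Approximation schemes for edit distance and LCS in quasi-strongly subquadratic time. arXiv:2603.29702, 2026.

[Ope26] OpenAI. An almost-linear approximation scheme for edit distance. Preprint, github.com/openai/math, 2026.

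[Sav70] W. J. Savitch. Relationships between nondeterministic and deterministic tape complexities. J. Comput. Syst. Sci., 1970.

[SL14] J. Steinhardt, P. Liang. Adaptivity and optimism: an improved exponentiated gradient algorithm. ICML 2014.

[SW23] Y. Syed, G. Wang. Optimal randomized multilevel Monte Carlo for repeatedly nested expectations. arXiv:2301.04095, 2023.

[Tve82] H. Tverberg. On the decomposition of $K_n$ into complete bipartite graphs. J. Graph Theory, 1982.

[Ukk85] E. Ukkonen. Algorithms for approximate string matching. Inf. Control, 1985.

[Val15] G. Valiant. Finding correlations in subquadratic time, with applications to learning parities and the closest pair problem. J. ACM, 2015.

[Wil14] R. Williams. Faster all-pairs shortest paths via circuit complexity. STOC 2014; arXiv:1312.6680.
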